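\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{latexsym}
\numberwithin{equation}{section}
\begin{document}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\begin{center}
{\Large \bf The size of the largest component below phase transition
in high-dimensional percolation.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider bond percolation on $Z^d$ for large $d$. For every $p$ below the
threshold we prove that the cluster of the origin has exactly $n$ vertices with
probability $An^{-3/2}r^{-n}(1+O(n^{-1/4}))$, uniformly up to the critical point.
This gives the size of the largest component in a box within a bounded error,
together with its limit law, in the form found by Erd\H{o}s and R\'enyi for the
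complete graph. We also show that a subcritical cluster of size $n$ has radius
of order $n^{1/4}$, and we identify the scaling function of the cluster size on
the subcritical side.
\end{abstract}

\section{Introduction.}

\subsection{Subcritical percolation.}

Let each nearest-neighbour edge of $Z^d$ be open with probability $p$,
independently of the others, and let $p_c=p_c(d)$ be the percolation threshold.
Write ${\cal C}$ for the open cluster of the origin, $|{\cal C}|$ for the number
of its vertices, and
\[
P_n=P_n(p)={\bf P}\{|{\cal C}|=n\}.
\]
Let $G_N(p)$ be the graph formed by the open edges in the box
$B(N)=\{-N,\ldots,N\}^d$. We put $V=|B(N)|$ and denote by $C_1(G)$ the size of the
largest component of a graph $G$.

For the complete graph the subcritical phase has been understood since
\cite{ER}. If $c<1$ and $I=c-1-\log c$, then
\begin{equation}\label{er}
I\,C_1(G_{n,c/n})=\log n-\tfrac52\log\log n+O_P(1),
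\end{equation}
and the law of the last term is known. The coefficient $5/2$ comes from the total
progeny of the $Po(c)$ branching process, which equals $n$ with probability
\begin{equation}\label{borel}
(1+o(1))\,\frac{1}{c\sqrt{2\pi}}\,n^{-3/2}e^{-In}.
\end{equation}

Turova \cite{T1} recognized $e^{I}$ as a radius of convergence. For the rank 1
case of the inhomogeneous random graph of \cite{BJR} she proved that
$C_1/\log n$ tends to $1/\log r$, where $r$ is the radius of convergence of the
generating function of the total progeny. Further kernels are treated in
\cite{T2}. One application in \cite{T1} is to the graph $G_N(p)$ with
independent long-range edges added. These edges provide a branching process,
hence a closed equation for the generating function. For the lattice alone no
such equation is available.

On the lattice one defines in the same way
\begin{equation}\label{r}
r=r(p)=\sup\{z\geq1:{\bf E}z^{|{\cal C}|}<\infty\},\qquad \zeta=\zeta(p)=\log r .
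\end{equation}
It is known that $1<r<\infty$ for $0<p<p_c$, and that
${\bf E}|{\cal C}|\to\infty$ as $p\uparrow p_c$ (\cite{AN,AB,Me}, see also
\cite{G}). Moreover, $P_n=r^{-n+o(n)}$ \cite{KS} and $P_{n+1}/P_n\to1/r$
\cite{Ma}. The largest component was studied by Bazant \cite{Ba} and by van der
Hofstad and Redig \cite{HR}. It has size $(1+o(1))\zeta^{-1}\log V$, and its
fluctuations are of Gumbel type around a value defined through the tail of
$|{\cal C}|$. To locate this value as in (\ref{er}) one needs the subexponential
factor in $P_n$.

The long-standing prediction is that
\begin{equation}\label{conj}
P_n\sim A(p)\,n^{-\vartheta}r^{-n}\qquad\mbox{ for all }0<p<p_c,
\end{equation}
where $\vartheta$ depends only on $d$ and is determined by lattice animals
\cite{St,HL}. One expects $\vartheta=3/2$ for $d>8$ \cite{LI}, while
$\vartheta=0$ for $d=2$ and $\vartheta=1/2$ for $d=3$ \cite{PS}. As far as we
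know, (\ref{conj}) has not been proved for any $d\geq2$ and $0<p<p_c$.

The closest results concern high dimensions. Hara and Slade found the singularity
exponent of the generating function for lattice trees and animals \cite{HS2},
and the exact asymptotic number of lattice trees \cite{HS3}. In \cite{HS4} they
proved $P_n\sim An^{-3/2}$ at the point $p=p_c$. For $p$ below $p_c$, Hutchcroft,
Michta and Slade \cite{HMS} bounded ${\bf P}\{|{\cal C}|\geq n\}$ from both
sides by multiples of $n^{-1/2}\exp\{-b(p_c-p)^2n\}$. The constants $b$ in the two
bounds differ, so that $\vartheta$ is not determined.

\subsection{Main results.}

We prove (\ref{conj}) in high dimensions, in the whole subcritical phase.

\begin{theo}\label{T1}
There are absolute constants $d_0$ and $C$ such that for all $d\geq d_0$ and
$0<p\leq p_c(d)$ there is $A=A(p)>0$ with
\begin{equation}\label{main}
\left|\frac{P_n}{A\,n^{-3/2}r^{-n}}-1\right|\leq Cn^{-1/4}
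\qquad\mbox{ for all } n\geq1 .
\end{equation}
Moreover, with $c=2dp$ and uniformly in $p$,
\begin{equation}\label{const}
A=\frac{1+O(d^{-1/2})}{c\sqrt{2\pi}},\qquad \zeta=c-1-\log c+O(d^{-1/2}).
\end{equation}
\end{theo}

Thus (\ref{borel}) holds on the lattice with perturbed constants. At $p=p_c$,
where $r=1$, we recover the asymptotics of \cite{HS4}. The next result is the
lattice form of (\ref{er}).

\begin{theo}\label{T2}
Fix $d\geq d_0$ and $p_0>0$. Let $p=p(N)\in[p_0,p_c)$ be constant or, more
generally, satisfy $\zeta(p)\geq N^{-1/4}$. Then as $N\to\infty$
\begin{equation}\label{law}
\sup_{k\geq1}\left|{\bf P}\{C_1(G_N(p))<k\}
-\exp\left\{-\frac{A\,V}{1-e^{-\zeta}}\,k^{-5/2}e^{-\zeta k}\right\}\right|\to0 .
\end{equation}
In particular,
\begin{equation}\label{loglog}
\zeta\,C_1(G_N(p))=\log(V\zeta^{3/2})-\tfrac52\log\log V+O_P(1).
\end{equation}
\end{theo}

The second exponent of lattice animals describes their radius. It also takes
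its predicted value.

\begin{theo}\label{T3}
For $d\geq d_0$ and $0<p<p_c$ there is $R=\sqrt{\pi/2}+O(d^{-1/2})$, $R>0$, such
that as $n\to\infty$
\[
{\bf E}\Big(\frac1n\sum_{x\in{\cal C}}|x|^2\ \Big|\ |{\cal C}|=n\Big)\sim R\,n^{1/2}.
\]
\end{theo}

As in \cite{T1}, we study ${\bf E}z^{|{\cal C}|}$ beyond $z=1$. The equation of
the branching process is replaced by an exact differential equation,
(\ref{ode}) below. To derive it we cut the cluster at its pivotal edges. This is
the idea of the lace expansion \cite{HS1}, from which we also take the continuity
argument of Section \ref{boot}. Repeated expansions and complex $z$ were used in
\cite{HS3,HS4}.

Three further points make the proof work for $|z|>1$. First, the weight
$z^{|{\cal C}|}$ with real $z\geq1$ is compatible with the BK inequality. Second,
one telescoping identity gives both the expansion and its iterations. Third, all
the resulting diagrams are bounded at once by H\"older's inequality. The last
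step is wasteful in the dimension: our $d_0$ is large, and we do not reach the
conjectured range $d>8$.

\subsection{Example.}

The uniformity in (\ref{main}) allows $p$ to approach $p_c$. Fix $d\geq d_0$ and
write $A_c=A(p_c)$.

\begin{cor}\label{C1}
Let $p\uparrow p_c$. Then $A(p)\to A_c$ and
$\zeta(p)\sim\pi A_c^2/({\bf E}|{\cal C}|)^2$. If also $n\to\infty$ and
$n/({\bf E}|{\cal C}|)^2\to x\in[0,\infty)$, then
\begin{equation}\label{scal}
n^{3/2}P_n(p)\to A_c\,e^{-\pi A_c^2x}.
\end{equation}
\end{cor}

In high dimensions ${\bf E}|{\cal C}|$ is of order $(p_c-p)^{-1}$ \cite{AN,HS1}.
Hence (\ref{scal}) proves the scaling hypothesis for the cluster size \cite{St}
on the subcritical side, and identifies the scaling function. If in
Theorem \ref{T2} we let $p(N)\uparrow p_c$ and put $\ell=\log(V\zeta^{3/2})$,
then (\ref{law}) becomes
\[
{\bf P}\left\{\zeta\,C_1(G_N(p))-\ell+\tfrac52\log\ell\leq x\right\}
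\to\exp\{-A_ce^{-x}\}.
\]

\section{Proofs.}

\subsection{The generating function for the size of a cluster.}

We assume $0<p<p_c$ unless stated otherwise, and put $\varepsilon=d^{-1/2}$. Up to
the end of Section \ref{pT1} the constants $C$ do not depend on $d$, $p$ or the
parameter $s$ introduced below.

The letter $K$ denotes a finite connected subgraph of $Z^d$ containing $0$. In
set operations we identify it with its set of vertices. We regard ${\cal C}$ as
such a graph, and define the power series
\[
\mu(K)=z^{|K|-1}{\bf P}\{{\cal C}=K\},\qquad \tau(x)=\sum_{K\ni x}\mu(K),
\qquad\lambda=\frac{2dpz}{1-p},
\]
\[
g=\tau(0)=\sum_nP_nz^{n-1},\qquad \chi=\sum_x\tau(x)=\sum_nnP_nz^{n-1},
\qquad X=1+\lambda\chi .
\]
A subscript $s$ means evaluation at $z=s$. Let $e_x$ be the indicator of the
point $x$, and let $D$ be the uniform distribution on the $2d$ neighbours of $0$.
The Fourier transform is $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$, and the torus
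$[-\pi,\pi]^d$ carries the uniform probability measure.

Fix $1\leq s<r$ and $\sigma\in\{0,1/4\}$. For a function
$f(x)=\sum_{j\geq0}f_j(x)z^j$ on $Z^d$ set
\[
\|f\|=\sum_{x}\sum_{j}(1+\|x\|_1)^2(1+j)^{\sigma}|f_j(x)|s^j,\qquad
\bar f=\sum_xf(x).
\]
A power series $h$ is identified with $he_0$. The norm is submultiplicative under
convolution, and $\|\bar f\|\leq\|f\|$. We write
\[
\nu(K)=\|\mu(K)\|=|K|^{\sigma}s^{|K|-1}{\bf P}\{{\cal C}=K\},
\]
so that $\|g\|=\sum_K\nu(K)$.

\begin{prop}\label{P}
For every $M$ there are $d_0$ and $C$ with the following property. If
$d\geq d_0$ and
\begin{equation}\label{hyp}
\lambda_s\leq3,\qquad \sup_k\,(1-\hat D(k))|\hat\tau_s(k)|\leq8,\qquad\|g\|\leq M,
\end{equation}
then there are a function $\Pi$ and a power series $\Psi$ such that
\begin{equation}\label{two}
\tau=\Pi*(e_0+\lambda D*\tau),
\end{equation}
\begin{equation}\label{three}
\sum_nn^2P_nz^{n-1}=\Psi X^3,
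\end{equation}
\begin{equation}\label{small}
\|\Pi-g\|+\|\Psi-g\|\leq C\varepsilon .
\end{equation}
\end{prop}

Since $\lambda$ has no constant term, (\ref{two}) and (\ref{three}) determine
$\Pi$ and $\Psi$ as formal power series. Hence these do not depend on $s$ or
$\sigma$, and $\Pi$ has the symmetries of the lattice. The content of the
proposition is the bound (\ref{small}).

\subsection{Diagrams.}

We begin with a form of the BK inequality \cite{BK} for functions; see \cite{GR}
for more general statements.

\begin{lem}\label{LBK}
Let $f_1,\ldots,f_m$ be non-negative increasing functions of the set $\omega$ of
open edges. Then
\[
{\bf E}\sup\prod_if_i(\omega_i)\leq\prod_i{\bf E}f_i(\omega),
\]
where the supremum is over pairwise disjoint finite subsets
$\omega_1,\ldots,\omega_m$ of $\omega$.
\end{lem}

\noindent{\bf Proof.}
By monotone convergence we may assume that there are finitely many edges, and by
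induction that $m=2$. Replace the edges one at a time by two independent copies,
the first reserved for $f_1$ and the second for $f_2$. Condition on all the edges
except the current one. Let $M_{ij}$ be the supremum when this edge is available
to $f_1$ if and only if $i=1$, and to $f_2$ if and only if $j=1$. The
replacement changes the conditional mean from $p\max(M_{10},M_{01})+(1-p)M_{00}$ to
\[
p^2M_{11}+p(1-p)(M_{10}+M_{01})+(1-p)^2M_{00}.
\]
This is not smaller, since $M_{ij}$ increases in both indices. After the last
replacement the mean is ${\bf E}f_1\,{\bf E}f_2$. \hfill$\Box$

\medskip

We apply the lemma as follows. If edge-disjoint connected graphs $K_i$ have a
connected union which spans $K$, then $|K|-1\leq\sum_i(|K_i|-1)$, so that
\begin{equation}\label{sub}
s^{|K|-1}\leq\prod_is^{|K_i|-1}.
\end{equation}
Let ${\cal C}(x)$ be the cluster of $x$. As $s\geq1$, the function
$s^{|{\cal C}(x)|-1}{\bf 1}\{y\in{\cal C}(x)\}$ is increasing. Its mean is
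$\tau_s(y-x)$.

For example, split a spanning tree of ${\cal C}$ into its branches at $0$. This
gives $g_s\leq(1+psg_s)^{2d}$. Alternatively, if $0\neq x\in{\cal C}$, split it
into the first edge on the way to $x$ and the two remaining parts. We obtain
\begin{equation}\label{g}
g_s\leq e^{\lambda_sg_s},\qquad
\tau_s(x)\leq\lambda_sg_s\,(D*\tau_s)(x)\quad\mbox{ for }x\neq0 .
\end{equation}

A {\it bridge} of a connected graph is an edge whose removal disconnects it. We
say that $u$ lies {\it between} $a$ and $b$ in $K$ if no bridge separates $u$ from
both $a$ and $b$. By Menger's theorem, this means that $K$ contains edge-disjoint
paths from $u$ to $a$ and from $u$ to $b$. We write $u\Leftrightarrow0$ if $u$ lies
between $0$ and $0$. All the vertices of a self-avoiding path from $0$ to $u$ lie
between its ends, so
\begin{equation}\label{len}
1+\|u\|_1\leq\#\{x\in K: x\mbox{ lies between }0\mbox{ and }u\}.
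\end{equation}

A {\it diagram} is a finite connected multigraph in which every (oriented) edge
$e$ carries a non-negative summable function $f_e$. Given the positions in $Z^d$
of some vertices, its {\it value} is the sum of $\prod_ef_e(x_{e^+}-x_{e^-})$ over
the positions of the others. A {\it point} of a diagram is either a vertex, or a
new vertex which subdivides an edge carrying $\tau_s$ into two such edges.

A {\it marking} is a list $x_0=0,x_1,\ldots,x_m$, $m\geq1$, in which every $x_i$
with $i\geq1$ is either declared {\it free} or required to lie between two
specified earlier entries. A graph $K$ {\it fits} the marking if it contains all
the $x_i$ and meets these requirements.

The {\it diagrams of the marking} are built from the vertex $x_0$, with $\tau_s$
on all edges. We join $x_1,\ldots,x_m$ in turn to points of the diagram built so
far, using one edge for a free entry and two edges otherwise. At the end we
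subdivide one more edge. The number of ways to do this is bounded in terms of $m$.

\begin{lem}\label{LM}
The sum of $\nu(K)$ over all $K$ which fit a marking is at most $\|g\|$ times the
sum of the values of its diagrams.
\end{lem}

\noindent{\bf Proof.}
Suppose that ${\cal C}$ fits. We construct a connected union $U$ of edge-disjoint
open paths, starting from $U=\{0\}$. For a free $x_i$ take a path from $x_i$ to
$0$. Otherwise take edge-disjoint paths from $x_i$ to the two specified entries.
Stop each path at its first vertex in $U$ and add it to $U$; paths of length zero
are allowed. The new paths use no edge of the previous $U$. Hence the final $U$
realizes a diagram of the marking, before the last subdivision.

Connect the remaining vertices of ${\cal C}$ to $U$ by disjoint open trees $F_y$
rooted at the vertices $y$ of $U$. Then
$|{\cal C}|^\sigma\leq\sum_y|F_y|^\sigma$. For the term with index $y$, cut a path
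at $y$ and keep $F_y$ as a separate piece. Attach each of the other trees to a
path through its root. Now use (\ref{sub}), take a union bound over the diagram
and the positions of its unmarked vertices, and apply Lemma \ref{LBK}. Each path
contributes a factor $\tau_s$, and $F_y$ contributes
${\bf E}|{\cal C}|^\sigma s^{|{\cal C}|-1}=\|g\|$. \hfill$\Box$

\medskip

The proof uses only $s\geq1$. Take $\sigma=0$, $s=r$ and $m$ free entries, and omit
the last subdivision. This gives the tree graph bound of \cite{AN} with weights:
\[
\sum_nn^mP_nr^{n-1}\leq(2m-3)!!\,\chi_r^{2m-1}.
\]
If $\chi_r$ were finite, then $\sum_nP_nr^ne^{\delta n}$ would be finite for some
$\delta>0$, contrary to (\ref{r}). Therefore
\begin{equation}\label{div}
\chi_r=\infty .
\end{equation}

Every diagram used from now on has at most $L=100$ edges. Put
$\|f\|_*=\|\hat f\|_{L^L}$, and note that $\sup|f|\leq\|f\|_*$.

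\begin{lem}\label{LF}
Let $\Gamma(a)$ be the value of a diagram with at most $L$ edges, when one vertex
is placed at $0$ and another at $a$. If every bridge separates these two vertices,
then
\[
|\hat\Gamma(k)|\leq\prod_{e\ {\rm bridge}}|\hat f_e(k)|\prod_{{\rm other}\ e}\|f_e\|_* .
\]
In particular, a diagram without bridges and with one fixed vertex has value at
most $\prod_e\|f_e\|_*$.
\end{lem}

\noindent{\bf Proof.}
Choose a spanning tree. Apply Fourier inversion to the edges outside the tree, and
sum over the displacements along the tree edges. This gives
$\hat\Gamma(k)={\bf E}\prod_e\hat f_e(k_e)$, where the variables $k_e$ of the
non-tree edges are independent and uniform on the torus.

For a tree edge, $k_e$ is a signed sum of the variables of the fundamental cycles
through $e$, with $\pm k$ added if $e$ is on the tree path between the two
vertices. Thus $k_e=\pm k$ for a bridge, and $k_e$ is uniform for every other
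edge. H\"older's inequality completes the proof. For the last statement take
$k=0$. \hfill$\Box$

\medskip

The integral of $(1-\hat D)^{-j}$ is finite for $d>2j$. It is non-increasing in $d$
by Jensen's inequality, because $\hat D$ in dimension $d+1$ is an average of $d+1$
copies of $\hat D$ in dimension $d$. Also $\|\hat D\|_{L^{2L}}\leq C\varepsilon$,
since $\hat D$ is an average of $d$ independent bounded centred variables. Hence
for $d>4L^2$, under (\ref{hyp}),
\begin{equation}\label{rw}
\|\tau_s\|_*\leq C,\qquad
\|D\|_*+\|D*\tau_s\|_*+\big\|\hat D\,(1-\hat D)^{-L}\big\|_{L^L}\leq C\varepsilon .
\end{equation}

An {\it ear} is a new path, possibly closed, which joins two points of a diagram.
The edges of an ear are not bridges. In the diagrams of a marking, every entry
which is not free adds an ear. A free entry adds an ear if it is joined to an
existing vertex by one more edge.

\subsection{Proof of Proposition \ref{P}.}

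\subsubsection{The expansion.}

For a finite set $W\subset Z^d$ let $K_W$ be the component of $0$ in $K$ after the
vertices of $W$ are deleted. It is empty if $0\in W$. Set
\[
\tau^W(x)={\bf E}\left(z^{|{\cal C}_W|-1};\,x\in{\cal C}_W\right),\qquad
\xi(W)=e_0+\lambda\sum_vD(v)\,e_v*\tau^{W-v}.
\]
Since $s<r$, the norm of $\xi(W)$ is bounded uniformly in $W$.

Let $u\in K$, and suppose that some bridge separates $0$ from $u$. Delete the last
such bridge. Let $K^u$ be the component of $0$, and let $u^-$ be the end of the
bridge in $K^u$. We call $(K^u,u^-)$ the {\it predecessor} of $(K,u)$ and put
$S(u)=K\setminus K^u$. If $u\Leftrightarrow0$, there is no predecessor and we put
$S(u)=K$. In both cases
\begin{equation}\label{S}
a\in S(u)\quad\mbox{ if and only if }\quad u\mbox{ lies between }0\mbox{ and }a .
\end{equation}
For a function $F(K,u)$ define $\nabla F(K,u)=F(K,u)-F(K^u,u^-)$, omitting the
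second term if $u\Leftrightarrow0$.

\begin{lem}\label{LT}
Assume that $\mu(K)F(K,u)$ is a power series whose norm is at most $\nu(K)$ times
a polynomial in $|K|$. Then
\begin{equation}\label{tel}
\sum_K\mu(K)\sum_{y\in K}F(K,y)\,e_y
=\sum_K\mu(K)\sum_{u\in K}\nabla F(K,u)\;e_u*\xi(K-u).
\end{equation}
\end{lem}

\noindent{\bf Proof.}
All the sums converge absolutely, as $s<r$. Write $F(K,y)$ as the sum of $\nabla F$
over $(K,y)$ and its successive predecessors. The terms $\nabla F(K,y)$ give the
part of the right-hand side which comes from the summand $e_0$ of $\xi$.

Any other term corresponds to a unique decomposition of $K$ into a graph
$K'\ni0,u$, a bridge $uv$, and a graph $K''\ni v,y$ disjoint from $K'$. The term
equals $\nabla F(K',u)$. On the edges which touch $K'$, the events $\{{\cal C}=K\}$
and $\{{\cal C}=K'\}$ prescribe the same states, except for $uv$. Hence
\[
\mu(K)=\mu(K')\,\frac{pz}{1-p}\,z^{|K''|-1}\,
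{\bf P}\{K''\mbox{ is the cluster of }v\mbox{ in }Z^d\setminus K'\}.
\]
Summing over $K''$, $y$ and $v$ gives the rest of the right-hand side.
\hfill$\Box$

\medskip

Apply (\ref{tel}) to
\[
F_W(K,y)=z^{|K_W|-|K|}{\bf 1}\{y\in K_W\}-1 .
\]
The left-hand side is then $\tau^W-\tau$. The function $\Delta_W=\nabla F_W$ has
three properties.

\medskip
\noindent (a) $\Delta_W(K,u)$ depends on $W$ only through $W\cap K$.

\noindent (b) $\Delta_W(K,u)=0$ unless $W$ meets $S(u)$.

\noindent (c) $\|\mu(K)\Delta_W(K,u)\|\leq2\nu(K)$.
\medskip

\noindent
Property (a) is clear, and so is (b) when $u\Leftrightarrow0$. In the other case
suppose that $W$ misses $S(u)$. If $u^-\in(K^u)_W$, then $K_W=(K^u)_W\cup S(u)$.
If not, then $u\notin K_W$. Either way $F_W(K,u)=F_W(K^u,u^-)$. For (c), note that
$\mu(K)\Delta_W(K,u)$ consists of at most two monomials
$\pm{\bf P}\{{\cal C}=K\}z^j$ with $0\leq j\leq|K|-1$, and that $s\geq1$.

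Substituting the expression for $\tau^W-\tau$ into the definition of $\xi$, we get
\begin{equation}\label{fix}
\xi=\xi_0+{\cal T}\xi,\qquad \xi_0=e_0+\lambda D*\tau .
\end{equation}
Here $\xi_0$ does not depend on $W$, and
\[
{\cal T}\phi(W)=\lambda\sum_vD(v)\sum_K\mu(K)\sum_{u\in K}
\Delta_{W-v}(K,u)\;e_{v+u}*\phi(K-u).
\]

\begin{lem}\label{LC}
Assume (\ref{hyp}). Let $\|\phi(W)\|\leq\kappa+\sum_{b\in W}\gamma(b)$ for all $W$,
where $\kappa\geq0$ and $\gamma\geq0$ is summable. Then
$\|{\cal T}\phi(W)\|\leq\sum_{a\in W}\gamma'(a)$ for a summable $\gamma'\geq0$ with
\[
\|\gamma'\|_*\leq C\varepsilon\,(\kappa+\|\gamma\|_*).
\]
\end{lem}

\noindent{\bf Proof.}
By (b), (c) and (\ref{S}) we may take $\gamma'=C\,D*\Gamma$, where
\[
\Gamma(a)=\sum_{K\ni a}\nu(K)\sum_{u\ {\rm between}\ 0,\,a}(1+\|u\|_1)^2
\Big(\kappa+\sum_{b\in K}\gamma(b-u)\Big).
\]
Mark $a$ as free and $u$ between $0$ and $a$. By (\ref{len}), the weight
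$(1+\|u\|_1)^2$ is accounted for by two more entries between $0$ and $u$. In the
term with $\gamma$, mark $b$ as free and join it to $u$ by an edge carrying
$\gamma$.

Lemma \ref{LM} bounds $\Gamma$ by a sum of diagrams, each obtained by adding ears
to a path from $0$ to $a$. Their bridges lie on this path and carry $\tau_s$.
Replace $\Gamma$ by this bound. Then Lemma \ref{LF} gives
\[
|\hat\Gamma(k)|\leq C(\kappa+\|\gamma\|_*)\max\{1,|\hat\tau_s(k)|\}^L,
\]
and the claim follows from (\ref{hyp}) and (\ref{rw}). \hfill$\Box$

\medskip

Take $d$ so large that $C\varepsilon\leq1/2$ in Lemma \ref{LC}. Then
${\cal T}^j\xi(W)\to0$ for every $W$, and the series
$\alpha=\sum_{j\geq0}{\cal T}^je_0$ converges. The operator ${\cal T}$ commutes
with convolution by $\xi_0$, so iterating (\ref{fix}) yields
\begin{equation}\label{al}
\xi(W)=\xi_0*\alpha(W),\qquad\alpha=e_0+{\cal T}\alpha,
\end{equation}
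\begin{equation}\label{ga}
\|\alpha(W)-e_0\|\leq\sum_{b\in W}\gamma(b),\qquad\|\gamma\|_*\leq C\varepsilon .
\end{equation}
Here $\gamma$ is the sum of the successive majorants. It is summable, by the last
display of the preceding proof at $k=0$.

Now (\ref{tel}) with $F\equiv1$ gives (\ref{two}) with
\[
\Pi=\sum_K\mu(K)\sum_{u\Leftrightarrow0}e_u*\alpha(K-u).
\]
The term $u=0$, with $\alpha$ replaced by $e_0$, equals $g$. To bound the rest, use
(\ref{ga}) and mark $u$ between $0$ and $0$. Then mark two entries for the weight
$(1+\|u\|_1)^2$ and, if it is present, the free entry $b$, which is joined to $u$
by $\gamma$. The diagrams consist of ears, so they have no bridges.

A diagram containing $\gamma$ has value $O(\varepsilon)$ by Lemma \ref{LF}. In the
other diagrams $u\neq0$, so some edge has a non-zero displacement. By (\ref{g}) we
may replace $\tau_s$ on that edge by $C\,D*\tau_s$, and the value is again
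$O(\varepsilon)$ by (\ref{rw}). This proves $\|\Pi-g\|\leq C\varepsilon$.

\subsubsection{The second moment.}

Put $\alpha_x(W)=\overline{\alpha(W-x)}$. Summing (\ref{tel}) over $Z^d$ and using
(\ref{al}), we obtain
\begin{equation}\label{tel2}
\sum_K\mu(K)\sum_{y\in K}F(K,y)=X\sum_K\mu(K)\sum_{u\in K}\nabla F(K,u)\,\alpha_u(K).
\end{equation}
We shall apply this three times. Write $x\perp y$ if $0$ lies between $x$ and $y$.
For a function $\phi(K)$ let $\delta_u\phi(K)=\phi(K)-\phi(K^u)$, again omitting the
second term if $u\Leftrightarrow0$.

The set $\{y\in K:x\perp y\}$ is the component of $0$ after deleting the first
bridge which separates $0$ from $x$, or all of $K$ if there is no such bridge.
Hence {\it this set does not change when $(K,x)$ is replaced by its predecessor}.

First take $F(K,y)=|K|$, so that $\nabla F(K,u)=|S(u)|$. Use (\ref{S}) and
translate $u$ to the origin, which preserves $\mu$. This gives
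\[
\sum_K\mu(K)|K|^2=X\sum_K\mu(K)\sum_{x\perp y}\alpha_0(K).
\]
Next take $F(K,x)=\#\{y:x\perp y\}\,\alpha_0(K)$. By the observation above, the
right-hand side equals
\[
X^2\sum_K\mu(K)\sum_{u\perp y}\alpha_u(K)\,\delta_u\alpha_0(K).
\]
Finally take $F(K,y)=\sum_{u:\,u\perp y}\alpha_u(K)\delta_u\alpha_0(K)$. The same
observation gives (\ref{three}) with
\begin{equation}\label{Psi}
\Psi=\sum_K\mu(K)\sum_{u\perp w}\alpha_w(K)\;\delta_w[\alpha_u\,\delta_u\alpha_0](K).
\end{equation}

To estimate (\ref{Psi}) we need the differences
$\partial_S\phi(W)=\phi(W)-\phi(W\setminus S)$ of $\alpha_x$. In the equation
$\alpha=e_0+{\cal T}\alpha$ the set $W$ enters only through $\Delta$. By (a), the
difference of $\Delta$ with respect to sets $S_1,\ldots,S_j$ vanishes unless the
cluster meets all of them. Together with (b), (c) and (\ref{ga}) this gives for
$j=1,2$
\begin{equation}\label{diff}
\begin{split}
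\|\partial_{S_1}\cdots\partial_{S_j}\alpha_x(W)\|\leq C\sum_v&D(v-x)
\sum_{K'\ni v}\nu(K'-v)\prod_{i=1}^j|S_i\cap K'|\\
&\times\sum_{a\in W\cap K'}\ \sum_{y\ {\rm between}\ v,\,a}
\Big(1+\sum_{b\in K'}\gamma(b-y)\Big).
\end{split}
\end{equation}
Here $K'$ runs over the finite connected graphs containing $v$, and ``between''
refers to $K'$. Both (\ref{ga}) and (\ref{diff}) are increasing in $W$.

Let $u\perp w$, and suppose that $(K,w)$ has a predecessor. Passing from $K$ to
$K^w$ changes neither the bridges between $0$ and $u$ nor the part of $K$ beyond
them. Therefore
\[
\delta_w[\alpha_u\delta_u\alpha_0](K)
=\alpha_u(K)\,\partial_{S(w)}\delta_u\alpha_0(K)
+\partial_{S(w)}\alpha_u(K)\,\delta_u\alpha_0(K^w),
\]
where $\delta_u$ is the identity if $u\Leftrightarrow0$, and $\partial_{S(u)}$
otherwise.

Thus every summand of (\ref{Psi}) is a sum of at most two products of three
factors, based at $0$, $u$ and $w$. A factor based at $x$ is $\alpha_x$ or a
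difference of it, evaluated at a subset of $K$. Moreover:

\medskip
\noindent (i) either $u\Leftrightarrow0$, or $\partial_{S(u)}$ acts on the factor
based at $0$;

\noindent (ii) either $w\Leftrightarrow0$, or $\partial_{S(w)}$ acts on the factor
based at $0$ or on the one based at $u$.
\medskip

Bound each difference by (\ref{diff}) with $W=K$; this brings its own cluster $K'$.
Write each other factor as $1+(\alpha_x-1)$ and use (\ref{ga}). The term with
$u=w=0$ and three factors $1$ equals $g$. In all the other terms we drop the
condition $u\perp w$ and apply Lemma \ref{LM} to $K$ and to each $K'$, marking the
points in the following order.

\begin{enumerate}
\item If the factor based at $0$ is a difference, join the root $v$ of its cluster
$K'$ to $0$ by the edge $D$, and mark $a$ as free in both $K$ and $K'$. This adds
an ear passing through $v$ and $a$. In $K'$ mark $y$ between $v$ and $a$, and then
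the free entry $b$, if present, joined to $y$ by $\gamma$. These are ears too.

\item If $u\Leftrightarrow0$, mark $u$ in $K$ between $0$ and $0$. Otherwise, by (i)
and (\ref{diff}), there is a summation over a point $a'\in S(u)\cap K'$. Mark $a'$
as free in both $K$ and $K'$; its two edges form an ear. Then mark $u$ in $K$
between $0$ and $a'$, as (\ref{S}) allows.

\item If the factor based at $u$ is a difference, treat it as in step 1, with $v$
joined to $u$.

\item Treat $w$ as in step 2, using (ii) and the cluster of the factor on which
$\partial_{S(w)}$ acts.

\item For each remaining factor $\alpha_x-1$, mark its point $b$ as free in $K$ and
join it to $x$ by $\gamma$.
\end{enumerate}

Every step adds only ears, so the combined diagrams have no bridges. Their number
is bounded, and each has fewer than $L$ edges. A diagram with an edge $D$ or
$\gamma$ has value $O(\varepsilon)$ by Lemma \ref{LF}, (\ref{rw}) and (\ref{ga}).
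In the remaining diagrams $(u,w)\neq(0,0)$, so some edge has a non-zero
displacement, and we use (\ref{g}) as before. Hence $\|\Psi-g\|\leq C\varepsilon$,
and the proposition is proved. \hfill$\Box$

\subsection{Proof of Theorem \ref{T1}.}\label{pT1}

\subsubsection{The a priori bound.}\label{boot}

Let $\sigma=0$. Then $\|g\|=g_s=\int\hat\tau_s$, so the second inequality in
(\ref{hyp}) implies the third with an absolute constant $M$. We show that for
large $d$ the first two inequalities imply
\begin{equation}\label{imp}
\lambda_s\leq2,\qquad\sup_k\,(1-\hat D(k))|\hat\tau_s(k)|\leq7 .
\end{equation}

Summing (\ref{two}) over $Z^d$ gives $\chi=\bar\Pi X$. Hence
\begin{equation}\label{Y}
XY=1,\qquad\mbox{ where }\ Y=1-\lambda\bar\Pi .
\end{equation}
In particular $0<Y_s\leq1$, so $\lambda_sg_s\leq1+C\varepsilon$ by (\ref{small}).
Since $g_s\geq1$, we get $\lambda_s\leq2$. By (\ref{g}) we also have
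$g_s\leq e^{1+C\varepsilon}$, and therefore $|\hat\Pi_s(k)|\leq3$.

The symmetry of $\Pi$, the bound (\ref{small}) and the inequality
$1-\hat D(k)\geq2|k|^2/(\pi^2d)$ give
\[
|\hat\Pi_s(0)-\hat\Pi_s(k)|\leq\frac{|k|^2}{2d}\sum_x|x|^2|\Pi_s(x)|
\leq C\varepsilon\,(1-\hat D(k)).
\]
Using $0\leq 1-\hat D\leq2$, we conclude that
\[
\begin{split}
1-\lambda_s\hat D(k)\hat\Pi_s(k)
&=Y_s+\lambda_s\big(\hat\Pi_s(0)-\hat\Pi_s(k)\big)+\lambda_s\hat\Pi_s(k)(1-\hat D(k))\\
&\geq\big(\tfrac12Y_s+1-Y_s-C\varepsilon\big)(1-\hat D(k))
\geq\big(\tfrac12-C\varepsilon\big)(1-\hat D(k)).
\end{split}
\]
By (\ref{two}), the left-hand side times $\hat\tau_s(k)$ equals $\hat\Pi_s(k)$.
This proves (\ref{imp}).

Now move along the following path. With $s=1$, raise the edge probability from $0$
to $p$; then raise $s$ towards $r(p)$. Along this path $\lambda_s$ is continuous,
and $\tau_s$ is continuous in $\ell^1$. Indeed, the contribution of the clusters of
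a given size is a polynomial in the two parameters, and the contribution of those
larger than $n$ is increasing in both and tends to $0$ as $n\to\infty$.

At the start $\lambda_s=0$ and $\hat\tau_s=1$, so (\ref{imp}) holds there. Since
(\ref{imp}) is strictly stronger than the first two inequalities in (\ref{hyp}),
it holds along the whole path. Letting $s\uparrow r$, we obtain $\lambda_r\leq2$,
$|\bar\Pi_r|\leq3$, and (\ref{small}) with $s=r$, $\sigma=0$.

\subsubsection{The singularity.}

From now on we regard all power series as functions of $t=z/r$. The functions $g$,
$\bar\Pi$, $\Psi$ and $Y$ are continuous on $|t|\leq1$ and analytic inside. By
(\ref{div}) and (\ref{Y}) we have $Y(1)=0$. Thus $\lambda_r\bar\Pi(1)=1$, which
gives $\lambda_r\geq1/3$ and
\[
\beta:=\lambda_r\Psi(1)=1+O(\varepsilon).
\]
By the definition of $X$ and by (\ref{three}),
\begin{equation}\label{ode}
\frac{dX}{dt}=\lambda_r\sum_nn^2P_nr^{n-1}t^{n-1}=\lambda_r\Psi X^3 .
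\end{equation}
Since $Y=1/X$ and $Y(1)=0$, this equation integrates to
\begin{equation}\label{sol}
Y(t)^2=2\lambda_r\int_t^1\Psi(t')\,dt' .
\end{equation}

We have $P_1=(1-p)^{2d}\geq e^{-\lambda_r}\geq e^{-2}$. So for real $t\in[0,1]$ both
$\Psi$ and $\bar\Pi$ are at least $P_1-C\varepsilon\geq e^{-2}/2$. Then (\ref{sol})
gives $X(t)\leq C(1-t)^{-1/2}$. Taking $t=1-1/(m+1)$ we find
\[
\sum_{n\leq m}nP_nr^{n-1}\leq C\sqrt m .
\]
Summation over dyadic intervals now gives $\sum_nn^{1/4}P_nr^{n-1}\leq C$.

Hence (\ref{hyp}) holds also for $\sigma=1/4$, for all $s<r$ and with an absolute
constant $M$. After increasing $d_0$ we may apply Proposition \ref{P} again. It
shows that $\|\Psi\|\leq C$ for $s=r$ and $\sigma=1/4$. Since
$|1-t^j|\leq2(j|1-t|)^{1/4}$ for $|t|\leq1$, we obtain on the closed disc
\begin{equation}\label{hol}
\lambda_r\Psi(t)=\beta+O(|1-t|^{1/4}),\qquad
Y(t)^2=2\beta(1-t)\big(1+O(|1-t|^{1/4})\big).
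\end{equation}

Choose an absolute constant $\eta>0$ such that the last error term is at most $1/2$
for $|1-t|\leq\eta$. In this region
$Y=\sqrt{2\beta}\,(1-t)^{1/2}(1+O(|1-t|^{1/4}))$, because $Y$ is positive for real
$t<1$. For $|t|\leq1$ and $|1-t|\geq\eta$ we use
$Y(t)=\lambda_r(\bar\Pi(1)-t\bar\Pi(t))$ and (\ref{small}):
\begin{equation}\label{away}
{\rm Re}\,Y(t)\geq\lambda_r\sum_nP_nr^{n-1}(1-{\rm Re}\,t^n)-C\varepsilon
\geq\frac{\eta^2}{6e^2}-C\varepsilon\geq\frac{\eta^2}{7e^2}.
\end{equation}
Here we kept only the term $n=1$ and used $1-{\rm Re}\,t\geq|1-t|^2/2$; the last
inequality holds for large $d$.

Combining the two regions with (\ref{ode}), we get for all $|t|<1$
\[
\lambda_r\sum_nn^2P_nr^{n-1}t^{n-1}
=\frac{1}{2\sqrt{2\beta}}\,(1-t)^{-3/2}+O(|1-t|^{-5/4}).
\]
The coefficient of $t^{n-1}$ in $(1-t)^{-3/2}$ is $2\sqrt{n/\pi}\,(1+O(1/n))$. By
Cauchy's formula on the circle $|t|=1-1/(n+1)$, the same coefficient of the error
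term is $O(n^{1/4})$. Therefore
\begin{equation}\label{coef}
\lambda_rn^2P_nr^{n-1}=\sqrt{\frac{n}{2\pi\beta}}\,\big(1+O(n^{-1/4})\big).
\end{equation}
This is (\ref{main}) for $p<p_c$, with $A=(1-p)/(2dp\sqrt{2\pi\beta})$.

\subsubsection{The constants and the critical point.}

Since $\lambda_r\leq2$, we have $p\leq1/d$, and the formula for $A$ in
(\ref{const}) follows. To find $\zeta$, put $h=1-Y=\lambda_rt\bar\Pi$ for
$0<t\leq1$. By (\ref{sol}) we have $(1-h)h'=\lambda_r\Psi$. Also
$\Psi(0)=\bar\Pi(0)=P_1$, so (\ref{small}) gives $\Psi-\bar\Pi=O(\varepsilon t)$.
Hence
\[
\frac{d}{dt}\Big(\log\frac ht-h\Big)=\frac{\Psi-\bar\Pi}{t\bar\Pi}=O(\varepsilon).
\]
Integration over $(0,1)$ yields $\log(\lambda_rP_1)=-1+O(\varepsilon)$. On the other
hand, $\log(\lambda_rP_1)=\log c+\zeta-c+O(1/d)$. This proves (\ref{const}).

Now fix $d$ and let $p\uparrow p_c$. By (\ref{main}),
\begin{equation}\label{chi}
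{\bf E}|{\cal C}|=A\sum_nn^{-1/2}e^{-\zeta n}\big(1+O(n^{-1/4})\big).
\end{equation}
The left-hand side tends to infinity, while $A$ stays between positive constants.
So $\zeta\to0$, and $r(p_c)=1$. Each $P_n$ is a polynomial in $p$. Therefore every
limit point $A^*$ of $A(p)$ satisfies
\[
|n^{3/2}P_n(p_c)/A^*-1|\leq Cn^{-1/4}\qquad\mbox{ for all } n.
\]
This shows that the limit point is unique, and that (\ref{main}) and (\ref{const})
hold at $p_c$ with $A_c=A^*$. Theorem \ref{T1} is proved.

Finally, (\ref{chi}) gives ${\bf E}|{\cal C}|\sim A_c\sqrt{\pi/\zeta}$. Together with
(\ref{main}) this proves Corollary \ref{C1}. \hfill$\Box$

\subsection{Proof of Theorem \ref{T2}.}

The reduction to the law of one cluster is in the spirit of \cite{HR}. Constants
may now depend on $d$ and $p_0$. By (\ref{const}), $\zeta$ is bounded and $A$ lies
between positive constants. Let
\[
\Lambda(k)=\frac{A\,V}{1-e^{-\zeta}}\,k^{-5/2}e^{-\zeta k}.
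\]
Both terms in (\ref{law}) increase with $k$. The ratio $\Lambda(k)/\Lambda(k+1)$ is
bounded, and $\Lambda(1)\to\infty$. So it is enough to consider $k=k(N)$ for which
$\Lambda(k)$ stays in a compact subset of $(0,\infty)$. For such $k$
\begin{equation}\label{k}
\zeta k=\log(V\zeta^{3/2})-\tfrac52\log\log V+O(1),\qquad k=O(N^{1/4}\log N).
\end{equation}
In particular $e^{-\zeta k}\leq V^{-1/2}$ for large $N$, and Theorem \ref{T1} gives
\[
\sum_{n=k}^{2k}\frac{P_n}{n}\sim\frac{\Lambda(k)}{V},\qquad
\rho:={\bf P}\{|{\cal C}|\geq k\}=O(k/V),\qquad{\bf P}\{|{\cal C}|>2k\}=o(1/V).
\]

Let $J_x$ be the indicator that $k\leq|{\cal C}(x)|\leq2k$ and that $x$ is the
lexicographically first vertex of ${\cal C}(x)$. Put $Z=\sum_{x\in B(N)}J_x$. By
translation invariance ${\bf E}J_x=\sum_{n=k}^{2k}P_n/n$, so
${\bf E}Z\sim\Lambda(k)$.

The events $\{Z=0\}$ and $\{C_1(G_N(p))<k\}$ can differ only in two cases. Either
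some vertex of $B(N)$ has a cluster in $Z^d$ larger than $2k$, or some vertex within
distance $2k$ of the boundary has a cluster of size at least $k$. The probability
of this is $o(1)+O(N^{d-1}k\rho)=o(1)$.

The variable $J_x$ is independent of the family $\{J_y:\|x-y\|_\infty>5k\}$. If
$J_x=J_y=1$ and $x\neq y$, then the two clusters are disjoint, so
${\bf E}J_xJ_y\leq\rho^2$ by Lemma \ref{LBK}.

We use the Chen--Stein bound \cite[Theorem 1]{AGG}. For a sum of indicators, each
independent of all those outside its neighbourhood, it bounds the total variation
distance to the Poisson law with the same mean by $2(b_1+b_2)$. Here $b_1$ is the
sum of ${\bf E}J_x{\bf E}J_y$ over neighbouring pairs, including $x=y$, and $b_2$ is
the sum of ${\bf E}J_xJ_y$ over distinct neighbouring pairs. In our case
\[
b_1+b_2=O(Vk^d\rho^2)=O(k^{d+2}/V)=o(1).
\]
Hence ${\bf P}\{Z=0\}=e^{-\Lambda(k)}+o(1)$. This proves (\ref{law}), and
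(\ref{loglog}) follows by (\ref{k}). \hfill$\Box$

\subsection{Proof of Theorem \ref{T3}.}

Write $f^{(2)}=\sum_x|x|^2f(x)$. The first moments of $\Pi$, $D$ and $\tau$ vanish by
symmetry, and $D^{(2)}=1$. So (\ref{two}) gives
$\tau^{(2)}=\Pi^{(2)}X+\lambda\bar\Pi(\chi+\tau^{(2)})$. By (\ref{Y}) this means
\[
\tau^{(2)}=\frac{\Pi^{(2)}+\lambda\bar\Pi^2}{Y^2}=\frac{H(t)}{1-t},\qquad
H=\frac{\Pi^{(2)}+\lambda\bar\Pi^2}{Q},\qquad Q=\frac{Y^2}{1-t}.
\]
If $\Psi=\sum_j\psi_jt^j$, then by (\ref{sol})
\[
Q(t)=2\lambda_r\sum_j\psi_j\,\frac{1+t+\ldots+t^j}{j+1}.
\]
Thus $Q$ has absolutely summable coefficients. By (\ref{hol}) and (\ref{away}) it
has no zeros in the closed disc, so by Wiener's lemma the coefficients of $1/Q$ are
absolutely summable as well. By (\ref{small}) the same is then true of $H$.
Therefore the coefficient of $t^{n-1}$ in $\tau^{(2)}$ converges to $H(1)$:
\[
r^{n-1}\,{\bf E}\Big(\sum_{x\in{\cal C}}|x|^2;\ |{\cal C}|=n\Big)\to
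H(1)=\frac{\lambda_r^{-1}+O(\varepsilon)}{2\beta}.
\]
By (\ref{coef}), $nP_nr^{n-1}\sim\lambda_r^{-1}(2\pi\beta n)^{-1/2}$. Dividing the two
relations proves the theorem, with
$R=\lambda_r\sqrt{2\pi\beta}\,H(1)=\sqrt{\pi/2}+O(\varepsilon)$. \hfill$\Box$

\end{document}
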